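\documentclass[10pt]{amsart}
\usepackage{amssymb}

\title[Chern character of quantum Teichm\"uller space]{The Chern character of quantum Teichm\"uller space at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\End}{\operatorname{End}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\nch}{\widehat{\operatorname{ch}}}
\newcommand{\U}{\mathcal{U}(N)}
\newcommand{\p}{\mathbf{p}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\T}[1]{\mathcal{T}_q(#1)}
\newcommand{\Te}{\mathcal{T}(\Sigma)}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theo}[Def]{Theorem}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem{prop}[Def]{Proposition}
\newtheorem{lemma}[Def]{Lemma}
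\newtheorem{coro}[Def]{Corollary}

\begin{document}

\begin{abstract}
At a root of unity of odd order $N$, the irreducible factors of the local representations of quantum Teichm\"uller space form projective bundles over the moduli space of curves. We compute their Chern character in closed form, in terms of the even Miller-Morita-Mumford classes. It follows that in genus at least $7$ these bundles are not projectively flat. We prove the analogous formula for the Kauffman bracket skein algebra of a closed surface when $N$ is a power of a large prime. Finally, we show that the even Miller-Morita-Mumford classes are bounded, as conjectured by Morita.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix $s\geq 1$ points $v_1,\dots,v_s$ on a closed oriented surface $\overline\Sigma$ of genus $g$, and assume that their complement $\Sigma$ has negative Euler characteristic. Write $\Te$ for the Teichm\"uller space of complete hyperbolic metrics of finite area on $\Sigma$, $d=3g-3+s$ for its complex dimension, and $\Gamma$ for the pure mapping class group. Each ideal triangulation $\lambda$ gives shear coordinates on $\Te$. Chekhov and Fock \cite{CF} (see also Kashaev \cite{Ka}) deformed them into the generators of a non-commutative algebra $\T\lambda$. The quantum Teichm\"uller space is made of these algebras and of the coordinate changes between them.

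Suppose that $q$ is a primitive $N$-th root of unity with $N$ odd, and let $\U$ be the group of $N$-th roots of unity. Bonahon and Liu \cite{BL} attach to each metric $m\in\Te$ and each $\p\in\U^s$ an irreducible representation $V_\p(m)$ of $\T\lambda$, of dimension $N^d$. These are the building blocks of the local representations of Bai, Bonahon and Liu \cite{BBL}. Indeed, Toulisse \cite{To} proved that a local representation lying over $m$ is the sum of the $V_\p(m)$ compatible with its central charge, each taken $N^g$ times.

A mapping class $\gamma$ does not act on $V_\p(m)$. It carries it to $V_\p(\gamma m)$, by an intertwiner built from cyclic quantum dilogarithms. One thus obtains a projective bundle $V_\p$ over the moduli space $\mathcal M_{g,s}$. A bundle of this kind was introduced in \cite{BBL} for local representations; see \cite{Maz,BB,Is} for the precise treatment of the intertwiners. In Witten-Reshetikhin-Turaev theory the corresponding bundles are projectively flat, and this is where the quantum representations of $\Gamma$ come from. It is natural to ask whether $V_\p$ is flat too, and otherwise what its characteristic classes are.

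A projective bundle $V$ of rank $r$ has a normalized Chern character $\nch(V)=\ch(V)e^{-c_1(V)/r}$, which contains all its rational characteristic classes. Denote by $\kappa_m$ the Miller-Morita-Mumford classes and by $B_m$ the Bernoulli numbers. We prove:

\begin{maintheo}
Let $q$ be a primitive $N$-th root of unity with $N$ odd, and let $\p\in\U^s$. Then, in $H^*(\mathcal M_{g,s};\Q)=H^*(\Gamma;\Q)$,
$$\nch(V_\p)=\prod_{i=1}^d\frac{\sinh(y_i/2)}{\sinh(y_i/2N)}
=N^{d}\exp\left(\sum_{k\geq1}\frac{B_{2k}}{2k\,(2k)!}\left(1-\frac1{N^{2k}}\right)\kappa_{2k}\right),$$
where $y_1,\dots,y_d$ are the Chern roots of the cotangent bundle of $\mathcal M_{g,s}$.
\end{maintheo}

The answer depends neither on $\p$ nor on the choice of the primitive root. Its first term after the rank is $\frac1{24}N^d(1-N^{-2})\kappa_2$, which settles the question of flatness.

\begin{coro}\label{notflat}
If $g\geq7$ and $N\geq3$, then $V_\p$ is not isomorphic, over any finite cover of $\mathcal M_{g,s}$, to a projectively flat bundle.
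\end{coro}

In other words, no continuous choice of bases makes the intertwiners independent of the hyperbolic metric, even up to scalars and on a subgroup of finite index.

The work that we know on these intertwiners concerns their scalar ambiguities \cite{Is}, or their traces for a single mapping class \cite{BL,BB,BWY,GY}. We know of no earlier computation of a higher characteristic class. The closest results are for the bundles of Witten-Reshetikhin-Turaev theory. Their Chern character is computed in \cite{MOPPZ}, and its normalized form is constant on the open moduli space. The classes of their invariant Hermitian forms are studied in \cite{DE}.

The proof never evaluates a dilogarithm. Modulo a prime factor of $N$, the inclusion of the center in $\T\lambda$ factors through the Frobenius morphism, an observation that goes back to Lusztig \cite{Lu} for quantum groups. The class of a Frobenius direct image is then given by the filtration that Pink and R\"ossler use to prove the Adams-Riemann-Roch theorem \cite{PR}. A similar computation occurs for differential operators in positive characteristic \cite{BMR}. To return to characteristic zero, we build a model of the moduli space out of products of spaces $\mathcal M_{0,k}$ and tori, whose cohomology does not depend on the characteristic. The odd classes are removed by a Galois argument in the style of Grothendieck \cite{Gr}.

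\medskip

The method applies to the Kauffman bracket skein algebra of a closed surface, whose representations \cite{BW3} motivated the last section of \cite{To}. There we obtain the formula on the whole smooth locus of the character variety, but only for $N$ a power of a sufficiently large prime (Theorem \ref{closed}).

Although $V_\p$ is not flat, its Chern numbers satisfy a Milnor-Wood inequality. By the Main Theorem, this reduces to the boundedness of the classes $\kappa_{2k}$. Morita \cite{Mo2} observed that the odd classes are bounded and conjectured the same for the even ones. We prove this in Theorem \ref{bounded}, by an argument independent of the rest of the paper. We are not aware of an earlier proof.

\medskip

Section \ref{bundles} describes the bundles $V_\p$ and their integral model. Section \ref{mainsection} contains the proof of the Main Theorem. The skein algebra is treated in Section \ref{skein}, and boundedness in Section \ref{boundedness}.

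\section{Chekhov-Fock algebra and bundles over the moduli space}\label{bundles}

Throughout, $N\geq3$ is odd, since the Main Theorem is trivial for $N=1$. We let $R\subset\C$ be the ring obtained from $\Z[\U]$ by inverting the integers prime to $N$. All the formulas below have coefficients in $\Z[q^{\pm1}]$, and we consider our algebras over $R$.

\subsection{The Chekhov-Fock algebra}

Let $\lambda$ be an ideal triangulation, with edges $\lambda_1,\dots,\lambda_n$, where $n=2d+s$. Counting with signs the corners between $\lambda_i$ and $\lambda_j$ gives a skew-symmetric matrix $(\sigma_{ij})$. The algebra $\T\lambda$ has invertible generators $X_1,\dots,X_n$ and relations $X_iX_j=q^{2\sigma_{ij}}X_jX_i$. For $\bk\in\Z^n$, set
$$X_\bk=q^{-\sum_{i<j}\sigma_{ij}k_ik_j}X_1^{k_1}\cdots X_n^{k_n}.$$

Let $\bk_j\in\Z^n$ count the ends of each edge at $v_j$, and let $\mathbf 1=(1,\dots,1)=\frac12\sum_j\bk_j$. These vectors generate a lattice $\Lambda_0$. The elements $P_j=X_{\bk_j}$, $H=X_{\mathbf 1}$ and $x_i=X_i^N$ are central, and $X_\bk^N=x^\bk$.

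\begin{lemma}\label{lattice}
Let $\delta$ be a set of edges of $\lambda$ which forms a connected, non-bipartite graph on all the punctures. Then the projection $\Z^n\to\Z^\delta$ maps $\Lambda_0$ isomorphically onto a direct summand of rank $s$.
\end{lemma}

\begin{proof}
The coordinate of $\sum_jt_j\bk_j$ on an edge joining $v_a$ to $v_b$ is $t_a+t_b$. Suppose that these numbers vanish on $\delta$. An odd cycle forces one $t_j$ to vanish, and by connectedness they all do. Suppose instead that they are integers. The same argument modulo $\Z$ shows that the $t_j$ are all congruent to $0$ or all congruent to $\frac12$. Hence $\sum_jt_j\bk_j\in\Lambda_0$.
\end{proof}

The lemma applies to $\delta=\lambda$. So the equations $x^\bk=1$, $\bk\in\Lambda_0$, define a split torus $T_\lambda\subset\mathbb G_m^n$ of dimension $2d$. Shear coordinates identify $\Te$ with the set of positive points of $T_\lambda$.

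Given $\p=(p_1,\dots,p_s)\in\U^s$, let $c\in\U$ be the square root of $p_1\cdots p_s$, and set
$$\A_{q,\p}(\lambda)=\T\lambda/(P_1-p_1,\dots,P_s-p_s,H-c).$$
This is a quantum torus on the lattice $\Z^n/\Lambda_0$. It is therefore free of rank $N^{2d}$ over the ring of functions on $T_\lambda$. By \cite[Theorems 20 and 21]{BL}, its fiber at any complex point has an irreducible representation of dimension $N^d$, so this fiber is a matrix algebra. At the point $m\in\Te$, the representation is $V_\p(m)$.

\subsection{The bundles $V_\p$}\label{changes}

The coordinate changes $\Psi_{\lambda\lambda'}$ are isomorphisms between the fraction division algebras of $\T{\lambda'}$ and $\T\lambda$. We use the following properties, proved in \cite{CF,Liu,BL}.
\begin{itemize}
\item[(C1)] They satisfy $\Psi_{\lambda\lambda''}=\Psi_{\lambda\lambda'}\circ\Psi_{\lambda'\lambda''}$ and commute with the action of $\Gamma$.
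\item[(C2)] If $\lambda'$ is obtained by flipping $\lambda_k$, the image of each generator is a monomial times a product of factors $(1+q^aX_k)^{\pm1}$. These formulas are the same for all values of $q$.
\item[(C3)] They preserve the $P_j$ and $H$. On the $x_i=X_i^N$, they act by the classical changes of shear coordinates.
\end{itemize}
Since $N$ is odd, $1+x_k=\prod_{a=0}^{N-1}(1+q^aX_k)$. The factors in (C2) are thus invertible wherever $1+x_k$ is, and in particular on $\Te$. We obtain a $\Gamma$-equivariant bundle of matrix algebras $\End(V_\p)$ on $\Te$, which is what we mean by the projective bundle $V_\p$.

For a bundle of matrix algebras $\A=\End(V)$ of degree $r$, the bundle $V$ exists only locally. However, $\mathcal B=V^{\otimes r}\otimes(\det V)^{-1}$ is a genuine vector bundle.

\begin{Def}
The \textit{normalized Chern character} $\nch(V)$ is the $r$-th root of $\ch(\mathcal B)$ whose constant term is $r$.
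\end{Def}

One has
\begin{equation}\label{square}
\ch(\A)=\nch(V)\,\nch(V^*).
\end{equation}
Replacing $V$ by its dual or by its complex conjugate multiplies the component of degree $2k$ by $(-1)^k$.

We use the classes $\kappa_m=\pi_*\big(c_1(\omega(D))^{m+1}\big)$. Here $\pi$ is the universal closed curve, $\omega$ is its relative canonical bundle and $D$ is the divisor of marked points.

\subsection{An integral model}

A \textit{diagram} $\X$ is a functor from a small category to smooth schemes of finite type over $\Z[\frac12]$, of a fixed relative dimension, whose arrows are open immersions. The category will be either equivalent to a finite one, or a mapping class group viewed as a category with one object. A vector bundle on $\X$ consists of a vector bundle on each scheme, together with isomorphisms along the arrows that are compatible with composition. The relative cotangent bundle $\Omega$ is an example. We write $|\X|$ for the homotopy colimit of the spaces of complex points, and $Y_{h\Gamma}$ for the homotopy quotient of a $\Gamma$-space $Y$.

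\begin{prop}\label{model}
There is a diagram $\X$, independent of $N$, with the following properties.
\begin{itemize}
\item[1.] Each scheme of $\X$ is a product of spaces $\mathcal M_{0,k}$ and of a split torus.
\item[2.] The algebras $\A_{q,\p}(\lambda)$ define a bundle of algebras $\A_{q,\p}$ on $\X_R$.
\item[3.] There is a map $\iota:\Te_{h\Gamma}\to|\X|$, with values in the real points, which pulls back $\A_{q,\p}$ to $\End(V_\p)$ and $\Omega$ to the complexification of the real cotangent bundle of $\Te$.
\end{itemize}
\end{prop}

\begin{proof}
An ideal cell decomposition is a set $\delta$ of edges of some ideal triangulation which cuts $\Sigma$ into unpunctured polygons. It is a connected graph on the punctures. Let $\mathcal P$ be the poset of those $\delta$ which are not bipartite. Our category has objects $\delta\in\mathcal P$, and its arrows $\delta\to\delta'$ are the $\gamma\in\Gamma$ with $\gamma\delta\subset\delta'$. It is equivalent to a finite category.

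1. Choose a triangulation $\lambda\supset\delta$. Up to sign, the shear coordinates on the diagonals of a $k$-gon of $\delta$ are cross-ratios of its vertices. They identify $\mathcal M_{0,k}$ with an open subscheme of $\mathbb G_m^{k-3}$. This gives an open subscheme
$$U'_\delta=\mathbb G_m^{\delta}\times\prod_{\text{polygons}}\mathcal M_{0,k}\ \subset\ \mathbb G_m^n.$$
If $\lambda_k$ is a diagonal, then $x_k$ and $1+x_k$ are units on $U'_\delta$. The flip of $\lambda_k$ changes the chart of one factor $\mathcal M_{0,k}$, and multiplies the coordinates on $\mathbb G_m^\delta$ by powers of these units. Any two triangulations containing $\delta$ are related by such flips, so $U'_\delta$ does not depend on $\lambda$. If $\delta\subset\delta'$, then $U'_\delta$ is open in $U'_{\delta'}$.

Set $\X(\delta)=U'_\delta\cap T_\lambda$. By Lemma \ref{lattice}, after a monomial change of coordinates on $\mathbb G_m^\delta$, the equations of $T_\lambda$ express $s$ of these coordinates as units on $\prod\mathcal M_{0,k}$. Hence $\X(\delta)\cong\mathbb G_m^{|\delta|-s}\times\prod\mathcal M_{0,k}$.

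2. Localize $\T\lambda$ over $U'_\delta$, and view the result as a subring of the division algebra. By (C2) and (C3), the flip of a diagonal identifies the subrings attached to $\lambda$ and $\lambda'$. By (C1), these identifications are compatible with each other and with $\Gamma$. By (C3), they descend to the quotients $\A_{q,\p}(\lambda)$.

3. The positive points of every $\X(\delta)$ form a copy of $\Te$. Their homotopy colimit is $(|\mathcal P|\times\Te)_{h\Gamma}$. It is thus enough to find an equivariant map $\Te\to|\mathcal P|$, and to take its graph.

Strebel differentials identify $\Te\times\mathbb R_{>0}^s$ equivariantly with the space of ideal cell decompositions with positive weights on the edges \cite{Ha}. The $j$-th coordinate $L_j$ is the total weight of the ends at $v_j$. Fix $L$ such that no sum $\sum_j\pm L_j$ vanishes. No bipartite graph carries weights with these totals, so the slice $\Te\times\{L\}$ only meets cells of $\mathcal P$. In the barycentric subdivision of the arc complex, a point of the open cell $\delta$ has a positive coordinate at the vertex $\delta$. Forgetting the coordinates at the vertices outside $\mathcal P$, and rescaling, gives the required map.
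\end{proof}

\section{Chern character of the bundles}\label{mainsection}

We first prove a Riemann-Roch formula for an arbitrary diagram, and then apply it to that of Proposition \ref{model}.

\subsection{Cohomology of diagrams}

The nerve construction turns a diagram into a simplicial scheme. For a $\Z[\frac12]$-algebra $O$, we write $H(\X_O)$ for the graded ring whose part of degree $2k$ is
$$\Big(\varprojlim_m H^{2k}_{\text{\'et}}\big(\X_O,\mu_{2^m}^{\otimes k}\big)\Big)\otimes\Q.$$
Vector bundles on $\X_O$ have Chern classes in this ring. They are functorial and satisfy the Whitney formula and the splitting principle \cite{Gr,Gi}.

The cohomology of a simplicial scheme is the limit of a spectral sequence that starts from the cohomology of its terms \cite{De}. Consequently, a comparison isomorphism which holds for each scheme of $\X$ also holds for $\X$. In particular, $H(\X_{\overline\Q})$ is the even $2$-adic cohomology of $|\X|$. For our categories the homology of $|\X|$ is finitely generated in each degree, so this ring contains $H^{\mathrm{even}}(|\X|;\Q)$, compatibly with Chern classes.

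\begin{Def}
An odd prime $\ell$ is \textit{good} for $\X$ if the following holds for the structure morphism $f$ of each scheme of $\X$: near $\ell$, the sheaves $R^if_*(\Z/2)$ are locally constant and their formation commutes with base change.
\end{Def}

The same then holds for $\Z/2^m$. Let $O\subset\overline\Q$ be the strict henselization of the ring of integers of a number field at a prime above a good prime $\ell$. Then the two restriction maps
\begin{equation}\label{special}
H(\X_{\overline{\mathbb F}_\ell})\longleftarrow H(\X_O)\longrightarrow H(\X_{\overline\Q})
\end{equation}
are isomorphisms. We need two facts from \cite[Th\'eor\`emes de finitude, and its appendix]{SGA}.
\begin{itemize}
\item[(G1)] All but finitely many primes are good.
\item[(G2)] Every odd prime is good if each scheme of $\X$ is the complement of a relative normal crossing divisor in a smooth proper scheme.
\end{itemize}

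\subsection{A Riemann-Roch formula}

In characteristic $\ell$, denote by $F$ the absolute Frobenius morphism. It commutes with all the arrows of a diagram.

\begin{theo}\label{RR}
Let $\X$ be a diagram for which every prime factor of $N$ is good. Suppose given a vector bundle $\A_M$ on $\X_R$ for each divisor $M$ of $N$, with $\A_1=\mathcal O$. Suppose also that, for each prime $\ell$ dividing $M$ and each homomorphism from $R$ to $k=\overline{\mathbb F}_\ell$,
\begin{equation}\label{frob}
\A_M\otimes k\cong F_*(\A_{M/\ell}\otimes k).
\end{equation}
Then the following hold in $H^*(|\X|;\Q)$.
\begin{itemize}
\item[1.] If $z_i$ are the Chern roots of $\Omega$, then
$$\ch(\A_N)=\prod_i\frac{1-e^{z_i}}{1-e^{z_i/N}}.$$
\item[2.] Assume that $\A_N$ is a bundle of algebras whose complex fibers are matrix algebras. Then applying complex conjugation to $R$ does not change its normalized Chern character.
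\end{itemize}
\end{theo}

\begin{proof}
1. Let $\Psi^\ell$ be the ring automorphism which multiplies the classes of degree $2j$ by $\ell^j$. Over $k$, we have $F^*L=L^{\otimes\ell}$ for every line bundle $L$. By the splitting principle, $\ch(F^*\mathcal G)=\Psi^\ell\ch(\mathcal G)$ for every vector bundle $\mathcal G$.

Let $\mathcal E$ be a vector bundle on $\X_k$. Since the schemes are smooth and the arrows are open immersions, $F_*\mathcal E$ is again a vector bundle on $\X_k$. We have
$$F^*F_*\mathcal E=(\mathcal O\otimes_{\mathcal O^\ell}\mathcal O)\otimes_{\mathcal O}\mathcal E.$$
Filter this bundle by the powers of the kernel $I$ of the product $\mathcal O\otimes_{\mathcal O^\ell}\mathcal O\to\mathcal O$. The filtration is canonical, so it is compatible with the arrows of $\X$.

In \'etale coordinates $t_i$, the algebra $\mathcal O\otimes_{\mathcal O^\ell}\mathcal O$ is generated over $\mathcal O$ by the elements $1\otimes t_i-t_i\otimes1$, with the only relations that their $\ell$-th powers vanish. Hence $\bigoplus_jI^j/I^{j+1}$ is the quotient of $\operatorname{Sym}\Omega$ by the $\ell$-th powers of the sections of $\Omega$ (compare \cite{PR}). Its Chern character is $\prod_i(1+e^{z_i}+\dots+e^{(\ell-1)z_i})$, and therefore
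$$\Psi^\ell\ch(F_*\mathcal E)=\ch(\mathcal E)\prod_i\frac{1-e^{\ell z_i}}{1-e^{z_i}}.$$

By (\ref{frob}), this gives
\begin{equation}\label{step}
\Psi^\ell\ch(\A_M)=\ch(\A_{M/\ell})\prod_i\frac{1-e^{\ell z_i}}{1-e^{z_i}}
\end{equation}
in $H(\X_k)$. The three bundles in (\ref{step}) are defined over a strict henselization $O$ of $R$. By (\ref{special}), the equality holds in $H(\X_O)$, then in $H(\X_{\overline\Q})$, and finally in $H^*(|\X|;\Q)$.

This last ring does not depend on $\ell$, so we may argue by induction on $M$. If the formula holds for $M/\ell$, the right hand side of (\ref{step}) is
$$\prod_i\frac{1-e^{\ell z_i}}{1-e^{\ell z_i/M}}.$$
Applying $(\Psi^\ell)^{-1}$ gives the formula for $M$.

2. Over the field $K=\Q(\U)$, the algebra $\A_N$ is Azumaya. So the associated vector bundle $\mathcal B$ of Subsection \ref{changes} is defined on $\X_K$. An element $\sigma\in\operatorname{Gal}(\overline\Q/\Q)$ acts on $H(\X_{\overline\Q})$ and sends $\ch(\mathcal B)$ to the Chern character of the conjugate bundle $\mathcal B^\sigma$. The orbit of $\ch(\mathcal B)$ is thus acted on through $\operatorname{Gal}(K/\Q)$.

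Apply (\ref{special}) to the strict henselization of $\Z$ at a prime $\ell$ dividing $N$. It shows that the inertia group at $\ell$ acts trivially on $H(\X_{\overline\Q})$. These inertia groups generate $\operatorname{Gal}(K/\Q)$. Hence $\ch(\mathcal B^\sigma)=\ch(\mathcal B)$ for every $\sigma$, and in particular for complex conjugation.
\end{proof}

\subsection{Proof of the Main Theorem}

Let $\X$ be the diagram of Proposition \ref{model}. The boundary of $\overline{\mathcal M}_{0,k}$ is a normal crossing divisor over $\Z$ \cite{Kn}. By (G2), every odd prime is good for $\X$.

For a divisor $M$ of $N$, the number $q^{N/M}$ is a primitive $M$-th root of unity. Let $\A_M$ be the bundle attached to $q^{N/M}$ and to the weights $p_j^{N/M}$. In $\A_M$, the function $x_i$ acts as $X_i^M$. We have $\A_1=\mathcal O$ and $\A_N=\A_{q,\p}$.

\begin{lemma}
The bundles $\A_M$ satisfy (\ref{frob}).
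\end{lemma}

\begin{proof}
The parameters of $\A_{M/\ell}$ are the $\ell$-th powers of those of $\A_M$. So over $k$ there is a ring isomorphism
$$\theta:\A_M(\lambda)\otimes k\longrightarrow\A_{M/\ell}(\lambda)\otimes k$$
which fixes each $X_i$ and raises scalars to the $\ell$-th power. It sends $x_i=X_i^M$ to $(X_i^{M/\ell})^\ell=x_i^\ell$. Hence $\theta(fa)=f^\ell\theta(a)$ for every function $f$ on $T_\lambda$.

This says that $\theta$ is an isomorphism of modules onto $F_*(\A_{M/\ell}(\lambda)\otimes k)$. It extends to the localizations over the $\X(\delta)$, because inverting $f$ or $f^\ell$ amounts to the same thing. By (C2), it commutes with the coordinate changes.
\end{proof}

We can now apply Theorem \ref{RR} and pull back by $\iota$. The bundle $\iota^*\Omega$ is the sum of the holomorphic cotangent bundle of $\Te$ and of its conjugate, so its Chern roots are the $\pm y_i$. The first part of the theorem gives
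$$\ch\big(\End(V_\p)\big)=\prod_{i=1}^d\frac{(1-e^{y_i})(1-e^{-y_i})}{(1-e^{y_i/N})(1-e^{-y_i/N})}=\prod_{i=1}^d\frac{\sinh^2(y_i/2)}{\sinh^2(y_i/2N)}.$$

Over the real points, conjugating $R$ replaces $V_\p$ by its complex conjugate. By the second part of the theorem, the components of $\nch(V_\p)$ of degree $2k$ with $k$ odd vanish. So $\nch(V_\p^*)=\nch(V_\p)$, and (\ref{square}) yields the first formula of the Main Theorem.

For the second formula, recall that
$$\log\frac{\sinh(y/2)}{y/2}=\sum_{k\geq1}\frac{B_{2k}}{2k\,(2k)!}\,y^{2k}.$$
The cotangent bundle of $\mathcal M_{g,s}$ is $\pi_*(\omega^2(D))$. The Grothendieck-Riemann-Roch theorem gives (see \cite{Ch})
$$\ch_m\big(\pi_*(\omega^2(D))\big)=\frac{B_{m+1}(2)\,\kappa_m-B_{m+1}(1)\sum_j\psi_j^m}{(m+1)!},$$
where $B_{m+1}(t)$ is the Bernoulli polynomial and $\psi_j$ is the cotangent class at $v_j$. For $m=2k\geq2$, one has $B_{m+1}(1)=0$ and $B_{m+1}(2)=m+1$. Hence
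\begin{equation}\label{powersum}
\sum_iy_i^{2k}=\kappa_{2k},
\end{equation}
which completes the proof. \qed

\begin{proof}[Proof of Corollary \ref{notflat}]
If $V_\p$ is projectively flat on a finite cover, then $\mathcal B$ is flat there and $\nch(V_\p)$ is constant. By transfer, $\kappa_2=0$ in $H^4(\Gamma;\Q)$. But for $g\geq7$ this degree is in the stable range \cite{Wa}, where $\kappa_2\neq0$ \cite{Mo1}.
\end{proof}

\section{Representations of the skein algebra}\label{skein}

In this section, $g\geq2$ and $\Gamma$ is the mapping class group of the closed surface $\overline\Sigma$. Let $\Sk_A$ be the Kauffman bracket skein algebra of $\overline\Sigma$, with $A=-\zeta$ and $\zeta$ a primitive $N$-th root of unity. We recall the facts that we need.
\begin{itemize}
\item[(S1)] Over any ground ring, $\Sk_A$ is free on the multicurves. The ring $\Sk_{-1}$ is commutative and finitely generated. Over $\C$, it is the ring of functions on the $\mathrm{SL}(2,\C)$ character variety \cite{PS}.
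\item[(S2)] Let $T_N$ be the Chebyshev polynomial of the first kind. There is a central homomorphism $\Sk_{-1}\to\Sk_A$ which sends each simple closed curve $K$ to $T_N(K)$ \cite{BW1}. By (S1), it is defined over $R$.
\item[(S3)] The algebra $\Sk_A$ is spanned by the ordered monomials in finitely many simple closed curves \cite{AF}. It is therefore a finite module over $\Sk_{-1}$.
\item[(S4)] At a smooth point of the character variety, the fiber of $\Sk_A$ is a matrix algebra of degree $N^{3g-3}$ \cite{FKL,GJS,FKL2}.
\end{itemize}

Let $X$ be the smooth locus of $\operatorname{Spec}\Sk_{-1}$ over $\Z[\frac12]$. By (S4), the skein algebra defines a $\Gamma$-equivariant projective bundle $V_A$ on $X(\C)$. Its fibers are the irreducible representations of Bonahon and Wong \cite{BW3}. The Goldman symplectic form is $\Gamma$-invariant, so the equivariant Chern roots of the cotangent bundle of $X(\C)$ can be written $\pm y_1,\dots,\pm y_{3g-3}$.

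\begin{theo}\label{closed}
For all but finitely many primes $\ell$, and for every power $N$ of $\ell$,
$$\nch(V_A)=\prod_{i=1}^{3g-3}\frac{\sinh(y_i/2)}{\sinh(y_i/2N)}\qquad\text{in }H^*_\Gamma\big(X(\C);\Q\big).$$
On the characters of Fuchsian representations, this class is given by the second formula of the Main Theorem, with $s=0$.
\end{theo}

\begin{proof}
The action of $\Gamma$ on $X$ is a diagram. Take $\ell$ good for it, which by (G1) excludes finitely many primes. For a divisor $M$ of $N$, let $\A_M$ be the skein algebra with parameter $A^{N/M}$. By (S2) and (S3), it is an equivariant coherent sheaf on $X_R$, and $\A_1=\mathcal O$.

Over $k=\overline{\mathbb F}_\ell$, there is an equivariant ring isomorphism $\theta:\A_M\otimes k\to\A_{M/\ell}\otimes k$ which fixes the multicurves and raises scalars to the $\ell$-th power. We have $T_\ell(t)\equiv t^\ell$ modulo $\ell$, and so $T_M\equiv(T_{M/\ell})^\ell$. Simple closed curves generate $\Sk_{-1}$, hence $\theta(fa)=f^\ell\theta(a)$ for all $f\in\Sk_{-1}\otimes k$. This proves (\ref{frob}).

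It remains to see that $\A_M$ is a vector bundle. Since $M$ is a power of $\ell$, the sheaf $\A_M\otimes k$ is an iterated Frobenius direct image of $\mathcal O$. Its fibers thus have dimension $M^{6g-6}$. By (S4), so do the fibers in characteristic zero. As $R$ is a discrete valuation ring, these are all the fibers. Since $X_R$ is reduced, $\A_M$ is locally free.

Theorem \ref{RR} now applies. Complex conjugation replaces $A$ by $A^{-1}$. Reflecting the interval in $\overline\Sigma\times[0,1]$ identifies $\Sk_{A^{-1}}$ with the opposite algebra of $\Sk_A$, equivariantly and over $\Sk_{-1}$. So $\nch(V_A)=\nch(V_A^*)$, and the formula follows from (\ref{square}).

The Fuchsian characters form $2^{2g}$ copies of the Teichm\"uller space of $\overline\Sigma$, along which the cotangent bundle of $X(\C)$ is the complexification of theirs. The last assertion follows from (\ref{powersum}).
\end{proof}

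\section{Boundedness of the Chern classes}\label{boundedness}

A real cohomology class of a group is \textit{bounded} if it is represented by a bounded cocycle. Bounded classes form a subring. By transfer, a class is bounded as soon as its restriction to a subgroup of finite index is.

\begin{theo}\label{bounded}
For $g\geq2$ and $s\geq0$, all the classes $\kappa_m\in H^{2m}(\Gamma;\mathbb R)$ are bounded.
\end{theo}

We use three known results.
\begin{itemize}
\item[(B1)] Let $G$ be a real linear algebraic group and $\rho:\Gamma\to G$ a homomorphism. The classes pulled back from $H^*(BG;\mathbb R)$ by $\rho$ are bounded \cite{Gro,Bu}.
\item[(B2)] The Hodge bundle $\mathbb E$ of a family of closed Riemann surfaces satisfies $\ch_{2j-1}(\mathbb E)=\frac{B_{2j}}{(2j)!}\kappa_{2j-1}$ \cite{Mu}.
\item[(B3)] Let $\pi:E\to B$ be a bundle of closed oriented surfaces, with vertical cotangent class $\psi$. Let $\mathbb H$ be a flat real symplectic bundle on $E$, and write $\mathbb H\otimes\C=\mathbb E\oplus\overline{\mathbb E}$ using a compatible complex structure. The flat bundle $\mathbb V=R^1\pi_*\mathbb H$ carries a non-degenerate symmetric form. Its positive and negative parts $\mathbb V_\pm$ satisfy
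$$\ch(\mathbb V_+\otimes\C)-\ch(\mathbb V_-\otimes\C)=\pm\,\pi_*\Big(\psi\coth(\psi/2)\,\ch(\mathbb E-\overline{\mathbb E})\Big).$$
This is the family signature theorem with local coefficients \cite{At,Me,RW}.
\end{itemize}
The idea is to apply (B3) to the cohomology of the branched covers of Kodaira and Atiyah \cite{At}.

\begin{proof}[Proof of Theorem \ref{bounded}]
On the universal curve, let $K=c_1(\omega)$, and let $S$ be a section with cotangent class $\psi$. From $KS=\psi S$ and $S^2=-\psi S$ we get
\begin{equation}\label{section}
(K+tS)^{m+1}=K^{m+1}+\big(1-(1-t)^{m+1}\big)\psi^mS.
\end{equation}
Taking $t=1$ shows that the class $\kappa_m$ of $\Sigma$ is that of $\overline\Sigma$ plus $\sum_j\psi_j^m$. Up to sign, each $\psi_j$ is the Euler class of an action on the circle, so it is bounded. We may thus assume that $s=0$. The odd classes are bounded by (B1) and (B2), applied to the action of $\Gamma$ on $H^1(\overline\Sigma;\mathbb R)$.

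Fix a point $v\in\overline\Sigma$. Take a connected unramified double cover of $\overline\Sigma$, and then a double cover of it branched at the two preimages of $v$. This gives a cover $\widehat\Sigma\to\overline\Sigma$ of degree $4$. The mapping classes of $(\overline\Sigma,v)$ that lift to $\widehat\Sigma$ form a subgroup of finite index. Their lifts form a finite extension of it, which is virtually torsion free. So some subgroup $\Gamma_1$ of finite index lifts homomorphically. We may assume that its image $\Gamma'$ in $\Gamma$ is torsion free.

Let $E$ and $B$ be the quotients of the Teichm\"uller spaces of $(\overline\Sigma,v)$ and $\overline\Sigma$ by $\Gamma_1$ and $\Gamma'$. The map $\pi:E\to B$ is a surface bundle whose fiber is an unramified cover of $\overline\Sigma$, of some degree $e$. Its vertical cotangent class is $\psi$, and $\pi_*\psi^{m+1}=e\,\kappa_m$.

Over $E$ we have a family of Riemann surfaces $\widehat\Sigma$. Let $\mathbb H$ be its first real cohomology and $\mathbb E$ its Hodge bundle. The relative canonical class of this family is the pull-back of $K+\frac12S$. By (\ref{section}), its $m$-th Miller-Morita-Mumford class is $4\big(\kappa_m+(1-2^{-m-1})\psi^m\big)$. Set $\alpha=\sum_j\frac{B_{2j}}{(2j)!}\kappa_{2j-1}$. Then (B2) gives
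$$\ch(\mathbb E-\overline{\mathbb E})=8\alpha+8\sum_{j\geq1}\frac{B_{2j}}{(2j)!}(1-4^{-j})\psi^{2j-1}=8\alpha+2\tanh(\psi/4).$$
Since $2\coth(2u)\tanh u=1+\tanh^2u$, the right hand side of (B3) is, up to sign,
$$8\alpha\cdot\pi_*\big(\psi\coth(\psi/2)\big)+\pi_*\Big(\psi\big(1+\tanh^2(\psi/4)\big)\Big).$$

The series $\psi\coth(\psi/2)$ is even, so the first term is a quadratic expression in the odd classes. It is therefore bounded in each degree. The left hand side of (B3) is bounded in each degree by (B1), applied to the orthogonal group of $\mathbb V$. So the second term is bounded in each degree as well.

In degree $4k$, with $k\geq1$, this term is $e\,t_k\,\kappa_{2k}$, where $t_k$ is the coefficient of $x^{2k}$ in $\tanh^2(x/4)$. As $\tanh^2=1-\tanh'$, the number $t_k$ is a non-zero multiple of $B_{2k+2}$, and does not vanish. Hence $\kappa_{2k}$ is bounded on $\Gamma'$, and so on $\Gamma$.
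\end{proof}

The factors $1-N^{-2k}$ in the Main Theorem all lie in $[0,1]$. We obtain a Milnor-Wood inequality which is uniform in $N$.

\begin{coro}
Let $g\geq2$ and $k\geq1$. There is a constant $C$, depending only on $g$, $s$ and $k$, with the following property. For every odd $N$, every $\p\in\U^s$, and every map $f$ from a closed oriented $4k$-manifold $B$ to the classifying space of $\Gamma$,
$$\left|\int_Bf^*\nch(V_\p)\right|\leq C\,N^{3g-3+s}\,\|B\|,$$
where $\|B\|$ is the simplicial volume of $B$.
\end{coro}

\end{document}
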